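\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{example}{\par\medskip\noindent{\bf Example}\hskip 0.5em\ignorespaces}{\par\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\renewcommand{\pmod}[1]{\,(\textup{mod}\,#1)}

\begin{document}

\title[Partitions modulo 3, ranks and cranks]{The partition function modulo $3$\\ and\\ nonvanishing of rank and crank differences}
\author{Claude}
\date{Autonomous unpublished manuscript}

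\begin{abstract}
We prove that every arithmetic progression contains $\gg X^{2/3}/(\log X)^3$ integers $n\le X$ for which the partition number $p(n)$ is not divisible by $3$. The previous bound, for the whole sequence, was $\sqrt X/\log\log X$. We obtain the same lower bound, modulo every prime, for differences of Dyson's ranks and of cranks. These results are special cases of a theorem on weakly holomorphic modular forms of half-integral weight and mock theta functions that have a pole modulo a prime. The proof uses the pole to show that certain large determinants of modular forms do not vanish, and then applies a bound of Sturm type to these determinants.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
\label{sec:intro}

F.~J.~Dyson \cite{Dy} introduced the rank of a partition in order to explain Ramanujan's congruences for the partition function $p(n)$ modulo $5$ and $7$. Let $N(r,t;n)$ be the number of partitions of $n$ whose rank is congruent to $r$ modulo $t$. Dyson's conjectures, which A.~O.~L.~Atkin and H.~P.~F.~Swinnerton-Dyer \cite{AS} proved, say that
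\begin{equation}\label{eq:dyson}
N(0,t;n)-N(r,t;n)=0
\end{equation}
for all $r$ when $t=5$ and $n\equiv4\pmod5$, and when $t=7$ and $n\equiv5\pmod7$. G.~E.~Andrews and F.~G.~Garvan \cite{AnG} found the crank, whose counting function $M(r,t;n)$ also explains the congruence modulo $11$. With $(x)_n=\prod_{j=0}^{n-1}(1-xq^j)$, the generating functions of the two statistics are
\[
R(z,q)=\sum_{n=0}^\infty\frac{q^{n^2}}{(zq)_n(q/z)_n},\qquad
C(z,q)=\frac{(q)_\infty}{(zq)_\infty(q/z)_\infty}.
\]
Both reduce to $\sum p(n)q^n$ at $z=1$. They are linked by the Rank-Crank PDE of Atkin and Garvan \cite{AtG}, which was extended to Appell functions of higher level by Zwegers \cite{Zw2} and by Chan, Dixit and Garvan \cite{CDG}.

Identities of this kind, together with the theory of modular forms, produce a great many congruences. Ono \cite{On} showed that for every prime $\ell\ge5$ there are congruences $p(An+B)\equiv0\pmod\ell$. Mahlburg \cite{Ma} and Bringmann and Ono \cite{BO} proved analogues for the crank and the rank. Much less is known about how often such congruences fail. It is expected that $\ell\nmid p(n)$ for a positive proportion of all $n$. The first quantitative result is due to Mirsky \cite{Mi}. After work of Nicolas, Ruzsa and S\'ark\"ozy \cite{NRS}, Ahlgren \cite{Ah} and others, Bella\"iche, Green and Soundararajan \cite{BGS} proved that
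\begin{equation}\label{eq:bgs}
\#\{n\le X:\ p(n)\not\equiv0\pmod\ell\}\gg\frac{\sqrt X}{\log\log X}
\end{equation}
for every prime $\ell$. Their method applies to all weakly holomorphic modular forms of half-integral weight. These include theta series, so the method cannot go beyond $\sqrt X$.

Very recently L.~Wang \cite{Wa} reached the exponent $3/4$ for $\ell=2$. His proof rests on the fact that the partition generating function is congruent modulo $2$ to a modular function of weight $0$. For odd $\ell$, \eqref{eq:bgs} is the best bound that we know of in the literature. The prime $3$ is the least understood. Radu \cite{Ra1} proved that there is no congruence $p(An+B)\equiv0\pmod3$, and it is not known whether $3$ divides $p(n)$ infinitely often.

Our goal is to replace the exponent $1/2$ in \eqref{eq:bgs} by $2/3$, and to do so in arithmetic progressions.

\begin{theorem}\label{thm:p}
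Let $\ell$ be a prime, and let $A\ge1$, $B$ and $\rho$ be integers. If $\ell\ge5$ and $\ell\mid A$, assume that $\left(\frac{1-24B}{\ell}\right)=1$. Then, as $X\to\infty$,
\[
\#\{n\le X:\ n\equiv B\pmod A,\ \ p(n)\not\equiv\rho\pmod\ell\}\gg\frac{X^{2/3}}{(\log X)^3}.
\]
\end{theorem}

For $\ell=3$ there is no condition on the progression. For $\ell\ge5$ some condition is needed, because each excluded class modulo $\ell$ contains progressions on which $\ell\mid p(n)$ \cite{AO}. Theorem \ref{thm:p} is a quantitative form of Radu's theorems \cite{Ra1,Ra2}, which state that there are no congruences on the progressions allowed here. It also follows that, for every $m\ge2$ and all large $X$, at least two residue classes modulo $m$ each contain $p(n)$ for $\gg X^{2/3}/(\log X)^3$ integers $n\le X$.

Our second result shows how often \eqref{eq:dyson} and its crank analogue fail, even as congruences.

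\begin{theorem}\label{thm:rank}
Let $\ell$ be a prime, $t\ge2$ and $r\not\equiv0\pmod t$. Then, as $X\to\infty$,
\[
\#\{n\le X:\ N(0,t;n)\not\equiv N(r,t;n)\pmod\ell\}\gg\frac{X^{2/3}}{(\log X)^3},
\]
and the same holds with $M$ in place of $N$.
\end{theorem}

The case $t=2$ for the rank concerns the coefficients of Ramanujan's third order mock theta function $R(-1,q)$. Both theorems follow from Theorem \ref{thm:main}, which covers every weakly holomorphic form of half-integral weight, and every mock theta function, that has integer coefficients and a \emph{pole modulo $\ell$}.

Several ingredients of the proof are borrowed. Kohnen and Ono \cite{KO} counted nonzero coefficients by using Sturm's bound \cite{St} to find one at a multiple of each of many primes. The use of a pole at a well-chosen cusp, together with the $q$-expansion principle, is due to Radu \cite{Ra1,Ra2}. It was adapted to mock theta functions by Ahlgren and Kim \cite{AK} and Andersen \cite{An}. The trace argument in Section \ref{sec:sturm} is Serre's \cite[\S3]{Se}. What we add is a determinant which turns a single application of Sturm's bound into many nonzero coefficients, together with a way of confining its poles to a small proportion of the cusps.

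The plan of the paper is as follows. Section \ref{sec:cusps} collects what we need about expansions at the cusps. In Section \ref{sec:sturm} we prove a bound of Sturm type in which most cusps play no part. In Section \ref{sec:main} we prove the main theorem and deduce Theorems \ref{thm:p} and \ref{thm:rank}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Expansions at the cusps}
\label{sec:cusps}

We write $e(x)=e^{2\pi ix}$, $q^\nu=e(\nu\tau)$ and $T^x=\smat1x01$. Fix a prime $\ell$ and an extension $v$ of the $\ell$-adic valuation to $\overline\Q\subset\mathbb C$, with $v(\ell)=1$. A \emph{unit} is an algebraic number of valuation $0$. For a series $F=\sum c_\nu q^\nu$ with coefficients in a number field, put $v(F)=\inf v(c_\nu)$. If $v(F)\ge0$, put
\[
\ord F=\min\{\nu:\ c_\nu\text{ is a unit}\},
\]
with $\ord F=\infty$ if $v(F)>0$. This is the order of the reduction of $F$, so $\ord(FG)=\ord F+\ord G$.

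For a function $F$ of weight $\kappa\in\frac12\Z$ and $\gamma=\smat abcd\in\SL_2(\mathbb R)$, let $(F|\gamma)(\tau)=(c\tau+d)^{-\kappa}F(\gamma\tau)$, with the principal branch. Then $(F|\gamma)|\gamma'=\pm F|\gamma\gamma'$, and the sign is $+$ if $\kappa\in\Z$.

We use the following standard facts about $\theta(\tau)=\sum_{n\in\Z}q^{n^2}$, which has weight $1/2$ (see \cite{Sh2}). It has no zeros in the upper half-plane, and $\theta|\gamma=\pm\theta$ for $\gamma\in\Gamma_1(4)$. The quotient $\theta(m\tau)/\theta(\tau)$ transforms under $\Gamma_0(4m)$ with the character $\left(\frac md\right)$. For $\gamma\in\SL_2(\Z)$, the function $\theta|\gamma$ is a root of unity times one of
\begin{equation}\label{eq:theta}
\theta(\tau),\qquad 2^{-1/2}\,\theta\Big(\frac{\tau+j}4\Big)\quad(j\in\Z),\qquad 2q^{1/4}\sum_{n\ge0}q^{n^2+n},
\end{equation}
and the first case occurs when $4\mid c$.

From now on $\kappa\in\frac12+\Z$ and
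\[
4\ell\mid N,\qquad N=N_0P,\qquad \ell\nmid N_0,\qquad P\text{ a power of }\ell.
\]
The space $M^!_\kappa(N)$ of weakly holomorphic forms of weight $\kappa$ on $\Gamma_1(N)$ consists of the $f$ for which $f\theta$ is weakly holomorphic of weight $\kappa+\frac12$ on $\Gamma_1(N)$. By a \emph{mock theta function} of weight $\kappa$ and level $N$ we mean the holomorphic part $f$ of a harmonic weak Maass form $\widehat f$ with the same transformation law, whose non-holomorphic part is supported on exponents $-dm^2$ with $m\in\Z$ and $d$ in a finite set of positive integers. In that case $f|\gamma$ means the holomorphic part of $\widehat f|\gamma$.

Restricting a form, weakly holomorphic or harmonic, to the exponents in a residue class modulo $t$ gives a form of level $Nt^2$. The operator
\[
U_t:\ \sum\phi(n)q^n\mapsto\sum\phi(tn)q^n
\]
maps $M_\kappa^!(N)$ to $M^!_\kappa(Nt)$. Both facts are standard; see \cite{Sh2} for holomorphic forms, the proofs being the same.

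Up to sign, $f|\gamma$ depends only on $\gamma$ modulo $N$. So there is a constant $\Lambda=\Lambda(f)\ge1$ such that all exponents of all the series $f|\gamma$, $\gamma\in\SL_2(\Z)$, are at least $-\Lambda$.

\begin{definition}\label{def:pole}
We say that $f$ has a \emph{pole modulo $\ell$} if there are $\gamma_0\in\Gamma_0(P)$ and $\nu_0<0$ such that the coefficient of $q^{\nu_0}$ in $f|\gamma_0$ is a unit.
\end{definition}

For instance, this holds if $f$ has integer coefficients and its principal part at $\infty$ is not divisible by $\ell$. The property is unchanged when $N$ is replaced by a multiple, since $\gamma_0$ may be altered modulo $N$.

\begin{lemma}\label{lem:translate}
Let $\alpha=\smat{a_1}{b_1}0{d_1}$ be an integer matrix with $a_1,d_1>0$, and let $\gamma\in\SL_2(\Z)$. Let $a_2$ be the greatest common divisor of the entries in the first column of $\alpha\gamma$. Then $\alpha\gamma=\gamma'\alpha'$ with $\gamma'\in\SL_2(\Z)$ and an integer matrix $\alpha'=\smat{a_2}{b_2}0{d_2}$, and for any function $F$ of weight $\kappa$,
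\begin{equation}\label{eq:translate}
(F\circ\alpha)|\gamma=\pm(d_1/d_2)^\kappa\,(F|\gamma')\circ\alpha'.
\end{equation}
Suppose that $f$ is a weakly holomorphic form or a mock theta function of level $N$, and that every prime factor of $a_1d_1$ is congruent to $1$ modulo $N$. Then $(f\circ\alpha)|\gamma$ is obtained from $f|\gamma$ by multiplying each exponent by
\[
\lambda=\frac{a_2^2}{a_1d_1}
\]
and each coefficient by a unit.
\end{lemma}

\begin{proof}
The factorization is the Hermite normal form. If $(c,d)$ and $(c',d')$ are the bottom rows of $\gamma$ and $\gamma'$, then $d_1(c\tau+d)=d_2(c'\alpha'\tau+d')$, which gives \eqref{eq:translate}. In the second case $a_1,d_1,a_2,d_2$ are all congruent to $1$ modulo $N$. Hence they are units, and $\gamma'\equiv T^{b_1}\gamma T^{-b_2}\pmod N$. So $f|\gamma'=\pm(f|\gamma)(\tau-b_2)$. Finally $a_2/d_2=\lambda$.
\end{proof}

Let $Q$ be a positive integer. For a series whose exponents have denominators prime to $Q$, define
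\[
\pi_r\sum_\nu c_\nu q^\nu=\sum_{\nu\equiv r\pmod Q}c_\nu q^\nu.
\]
The next lemma is the usual computation behind twisting.

\begin{lemma}\label{lem:sieve}
Let $\gcd(M,PQ)=1$, and let $K$ be a weakly holomorphic form of integral weight on $\Gamma(M)\cap\Gamma_1(PQ)$. For $\gamma=\smat abcd\in\Gamma_0(PQ^2)$, the exponents of $K|\gamma$ lie in $M^{-1}\Z$, and
\[
(\pi_rK)|\gamma=\pi_{a^2r}(K|\gamma).
\]
In particular $\pi_rK$ is a weakly holomorphic form on $\Gamma(MPQ^2)$.
\end{lemma}

\begin{proof}
The first claim holds because $\gamma T^M\gamma^{-1}\in\Gamma(M)\cap\Gamma_1(PQ)$. For any series $F$ with exponents in $M^{-1}\Z$ we have
\begin{equation}\label{eq:average}
\pi_rF=\frac1Q\sum_{j\bmod Q}e(-rMj/Q)\,F|T^{Mj/Q}.
\end{equation}
Put $x=Mj/Q$ and $y=d^2x$. Then
\[
T^x\gamma T^{-y}=\begin{pmatrix}a+xc&b-xbcd-xyc\\c&d-yc\end{pmatrix}.
\]
This is an integer matrix congruent to $\gamma$ modulo $M$. Modulo $PQ$ it is upper triangular with the same diagonal as $\gamma$. It therefore lies in $(\Gamma(M)\cap\Gamma_1(PQ))\gamma$, and $K|T^x\gamma=K|\gamma T^y$. Now use \eqref{eq:average}, replace $j$ by $a^2j$, and note that $ad\equiv1\pmod Q$.
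\end{proof}

\begin{corollary}\label{cor:half}
Let $Q$ be a power of $\ell$, $\Theta(\tau)=\theta(Q\tau)$ and $\gamma=\smat abcd\in\Gamma_0(PQ^2)$.
\begin{enumerate}
\item[(i)] The exponents of $\Theta|\gamma$ lie in $QN_0^{-1}\Z$, so multiplication by $\Theta|\gamma$ commutes with each $\pi_r$. Moreover $v(\Theta|\gamma)=0$, the leading coefficient is a unit, and the leading exponent is $0$ or $Q/4$.
\item[(ii)] If $f\in M^!_\kappa(N)$, then the exponents of $f|\gamma$ lie in $N_0^{-1}\Z$, and $(\pi_rf)|\gamma=\pi_{a^2r}(f|\gamma)$.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $(\Theta|\gamma)(\tau)=(\theta|\gamma')(Q\tau)$ with $\gamma'=\smat a{Qb}{c/Q}d\in\Gamma_0(P)$. So (i) follows from \eqref{eq:theta}, since $4\mid N_0$ if $\ell$ is odd and $4\mid P$ if $\ell=2$. For (ii), apply Lemma \ref{lem:sieve} with $M=N_0$ to $K=f\Theta$, which is a form on $\Gamma_1(NQ)$, and divide by $\Theta|\gamma$.
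\end{proof}

Lastly we need the $q$-expansion principle in the following form \cite[VII, Cor.~3.12 and 3.13]{DR}, \cite[Thm.~3.52]{Sh1}. The references treat holomorphic forms, and the general case follows on multiplying by a power of $\Delta=q(q)_\infty^{24}$.

\begin{theorem}[Deligne and Rapoport]\label{thm:DR}
Let $F$ be a weakly holomorphic form of integral weight on $\Gamma(N')$ with coefficients in $\Q(e(1/N'))$. Then for every $\gamma=\smat abcd\in\SL_2(\Z)$ the coefficients of $F|\gamma$ lie in $\Q(e(1/N'))$ and have bounded denominators. If $c$ is divisible by the largest power of $\ell$ dividing $N'$, then $v(F|\gamma)=v(F)$.
\end{theorem}

Applying this to $f\theta$ and using \eqref{eq:theta}, we see that if $f\in M_\kappa^!(N)$ has integer coefficients, then
\begin{equation}\label{eq:bounded}
\min_{\gamma\in\SL_2(\Z)}v(f|\gamma)>-\infty.
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
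\section{A bound of Sturm type through Serre's trace}
\label{sec:sturm}

Let $R$ be a power of $\ell$, and let $\ell\nmid M$. We write $\E$ for the average over $\gamma$ in the finite group $\Gamma(MR)\backslash\Gamma_0(R)$. In the following bound, the matrices outside $\Gamma_0(R)$ enter only through denominators. The poles at the corresponding cusps do not appear.

\begin{theorem}\label{thm:sturm}
Let $F$ be a weakly holomorphic form of integral weight $w$ on $\Gamma(MR)$ with coefficients in $\Q(e(1/MR))$. Suppose that $v(F)=0$ and that $v(F|\gamma)\ge-\mu$ for all $\gamma\in\SL_2(\Z)$. Then
\[
\E\ord(F|\gamma)\le\frac w{12}+(\mu+1)R.
\]
\end{theorem}

\begin{proof}
Let $J$ be the order of $\Gamma(MR)\backslash\Gamma_0(R)$, and let $\Phi$ be the product of the $F|\gamma$ over this group. Then $\Phi$ has weight $wJ$ on $\Gamma_0(R)$. By Theorem \ref{thm:DR}, $v(\Phi)=0$ and
\[
\ord\Phi=J\cdot\E\ord(F|\gamma).
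\]
Also $v(\Phi|\gamma)\ge-\mu J$ for all $\gamma\in\SL_2(\Z)$.

The form $E=\Delta(\tau)^R/\Delta(R\tau)$ has weight $12(R-1)$ on $\Gamma_0(R)$, and $E\equiv1\pmod\ell$. For $\gamma=\smat abcd\in\SL_2(\Z)$, formula \eqref{eq:translate} gives
\[
E|\gamma=d_2^{12}\,\frac{\Delta(\tau)^R}{\Delta((a_2\tau+b_2)/d_2)},\qquad d_2=\frac R{\gcd(R,c)}.
\]
Hence $v(E|\gamma)\ge12$ whenever $\gamma\notin\Gamma_0(R)$. Put $h=\lfloor\mu J/12\rfloor+1$, so that $12h>\mu J$ and $h\le(\mu+1)J$. Then
\[
\Psi=\sum_{\gamma\in\Gamma_0(R)\backslash\SL_2(\Z)}(\Phi E^h)|\gamma
\]
is a weakly holomorphic form of weight $W=wJ+12h(R-1)$ on $\SL_2(\Z)$, and $v(\Psi-\Phi)>0$. Sturm's bound \cite{St} in level one, applied to $\Psi\Delta^j$ with $j$ large, gives $\ord\Psi\le W/12$. Therefore
\[
\ord\Phi=\ord\Psi\le\frac{wJ}{12}+(\mu+1)JR. \qedhere
\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
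\section{Nonvanishing modulo $\ell$}
\label{sec:main}

In Sections \ref{subsec:idea}--\ref{subsec:multiples} we fix a form
\[
f=\sum_n\phi(n)q^n\in M_\kappa^!(N)
\]
with integer coefficients and a pole modulo $\ell$. We take $\gamma_0$ and $\nu_0$ as in Definition \ref{def:pole}, and let $a_0$ be the upper left entry of $\gamma_0$. Then $\ell\nmid a_0$, and $\nu_0\in N_0^{-1}\Z$ by Corollary \ref{cor:half}(ii) with $Q=1$. Implied constants depend only on these data and on $\ell$.

\subsection{The idea}
\label{subsec:idea}

Let $L$ be large. Let $s_1\ne s_2$ be primes in $(L,2L]$ that are congruent to $1$ modulo $N$. Let $Q$ be the largest power of $\ell^2$ with $Q^3\log Q\le L^3$, so that
\begin{equation}\label{eq:Q}
Q\asymp L(\log L)^{-1/3},\qquad P\le Q\le L.
\end{equation}
Put
\[
s=s_1s_2,\qquad M=N_0s,\qquad R=PQ^2,\qquad w=\kappa+\tfrac12,
\]
and choose an integer $r$ with
\begin{equation}\label{eq:r}
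a_0^2\,r\equiv\nu_0s^2\pmod Q.
\end{equation}
Since $\gcd(r,Q)$ divides the numerator of $\nu_0$, we have
\begin{equation}\label{eq:fibres}
\#\{a\in(\Z/Q\Z)^\times:\ a^2r\equiv x\pmod Q\}\ll1\qquad\text{for every }x.
\end{equation}
Define $\Theta(\tau)=\theta(Q\tau)$ and
\begin{align}
H(\tau)&=\sum_{m\ge0}\phi(sm)q^{m/s}=\frac1s\sum_{j\bmod s}f\Big(\frac{\tau+sj}{s^2}\Big),\label{eq:H}\\
G&=\pi_r(H\Theta)=\Theta\cdot\pi_rH.\label{eq:G}
\end{align}
Negative $m$ do not occur in \eqref{eq:H} because $s>\Lambda$.

We shall form a $k\times k$ determinant of translates of $G$, with rows indexed by matrices modulo $s_1$ and columns by matrices modulo $s_2$. At a positive proportion of the cusps, its order is at least the sum of $k$ distinct exponents $m/s$ with $\ell\nmid\phi(sm)$. Theorem \ref{thm:sturm} then shows that these exponents are small, provided that the determinant does not vanish modulo $\ell$.

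The pole of $f$ guarantees this for $k$ as large as a fixed multiple of $L$. The same pole also weakens the bound, and the operator $\pi_r$ is there to confine it to a proportion $O(1/Q)$ of the cusps.

\subsection{The function $G$}

\begin{lemma}\label{lem:level}
The product $H\Theta$ is a weakly holomorphic form of weight $w$ on $\Gamma_1(N)\cap\Gamma_0(4Q)\cap\Gamma^0(s)$, where $\Gamma^0(s)$ is defined by $s\mid b$. The function $G$ is a weakly holomorphic form of weight $w$ on $\Gamma(MR)$ with integer coefficients.
\end{lemma}

\begin{proof}
The form $f(\tau)\theta(s\tau)$ has weight $w$ and character $\left(\frac sd\right)$ on $\Gamma_1(N)\cap\Gamma_0(s)$. So does its image under $U_s$, which is $(f|U_s)\,\theta$. Multiplying by $\theta(s\tau)/\theta(\tau)$, we find that $(f|U_s)(\tau)\,\theta(s\tau)$ has trivial character on this group. Replacing $\tau$ by $\tau/s$ shows that $H\theta$ is a form on $\Gamma_1(N)\cap\Gamma^0(s)$. Since $Q$ is a square, $\Theta/\theta$ is invariant under $\Gamma_0(4Q)$. This proves the first claim.

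The group in that claim contains $\Gamma(M)\cap\Gamma_1(PQ)$, so the second claim follows from Lemma \ref{lem:sieve}.
\end{proof}

By Theorem \ref{thm:DR}, $v(G|\delta)\ge0$ for every $\delta\in\Gamma_0(R)$.

\begin{lemma}\label{lem:G}
There is a set $\mathcal E$ of $O(1)$ residue classes modulo $Q$ such that the following hold for all $\delta=\smat abcd\in\Gamma_0(R)$.
\begin{enumerate}
\item[(i)] We have $\ord(G|\delta)\ge-\Lambda s^2$. If $s\nmid a$, then $\ord(G|\delta)\ge-4\Lambda$. If $a^2r\notin\mathcal E$, then $\ord(G|\delta)\ge0$.
\item[(ii)] If $s\mid a$, $\delta\equiv\gamma_0\pmod N$ and $a\equiv a_0\pmod Q$, then
\[
\ord(G|\delta)\le\nu_0s^2+Q.
\]
\item[(iii)] If $\gcd(a,s)=1$ and $\delta\equiv I\pmod N$, then
\[
G|\delta=\Theta\sum_{m\equiv sa^2r\pmod Q}\phi(sm)\,e(mx/s)\,q^{m/s},
\]
where $x$ is an integer with $ax\equiv b\pmod s$.
\end{enumerate}
\end{lemma}

\begin{proof}
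By Lemma \ref{lem:sieve} and Corollary \ref{cor:half}(i),
\begin{equation}\label{eq:Gdelta}
G|\delta=\pi_{a^2r}\big((H\Theta)|\delta\big)=(\Theta|\delta)\cdot\pi_{a^2r}(H|\delta).
\end{equation}
Apply Lemma \ref{lem:translate} to the $j$-th term of \eqref{eq:H}, with $\alpha=\smat1{sj}0{s^2}$. The first column of $\alpha\delta$ has entries $a+sjc$ and $s^2c$. So this term contributes to $H|\delta$ the series $f|\delta$, with its coefficients multiplied by units and its exponents multiplied by
\[
\lambda_j=\frac{\gcd(a+sjc,s^2)^2}{s^2}.
\]

We always have $\lambda_j\le s^2$. If $s\nmid a$, say $s_2\nmid a$, then $\lambda_j\le s_1^2/s_2^2\le4$. Next, $\lambda_j$ is one of the nine numbers $g^2/s^2$ with $g\mid s^2$, and the negative exponents of $f|\delta$ lie in $N_0^{-1}\Z\cap[-\Lambda,0)$. Let $\mathcal E$ be the set of classes modulo $Q$ of the products of an element of the first set with an element of the second. Then every negative exponent of $H|\delta$ lies in a class of $\mathcal E$. Since $\Theta|\delta$ has no negative exponents, (i) follows from \eqref{eq:Gdelta}.

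Suppose that $s\mid a$. Then $\gcd(c,s)=1$, so exactly one $j$ modulo $s$ has $\lambda_j=s^2$, and all the others have $\lambda_j\le4L^2$. For large $L$ we have $\nu_0s^2<-4\Lambda L^2$. Under the hypotheses of (ii), $f|\delta=\pm f|\gamma_0$, so the coefficient of $q^{\nu_0s^2}$ in $H|\delta$ is a unit. By \eqref{eq:r} this term is retained by $\pi_{a^2r}$. By Corollary \ref{cor:half}(i) and \eqref{eq:Gdelta}, the series $\pi_{a^2r}(H|\delta)$ has nonnegative valuation, and $\ord(G|\delta)\le\nu_0s^2+Q/4$. This proves (ii).

In case (iii), the matrix $\delta T^{-x}$ lies in $\Gamma_1(N)\cap\Gamma_0(4Q)\cap\Gamma^0(s)$. Hence $(H\Theta)|\delta=H(\tau+x)\Theta(\tau)$, and we apply \eqref{eq:Gdelta}.
\end{proof}

\begin{lemma}\label{lem:denom}
There is a number $\mu\ll\log Q$ such that $v(G|\gamma)\ge-\mu$ for all $\gamma\in\SL_2(\Z)$.
\end{lemma}

\begin{proof}
By \eqref{eq:average}, \eqref{eq:H} and \eqref{eq:G}, $QG$ is a linear combination, with unit coefficients, of the functions $\Theta\cdot(f\circ\alpha)$ with
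\[
\alpha=\begin{pmatrix}Q&Mi+Qsj\\0&Qs^2\end{pmatrix},\qquad i,j\in\Z.
\]
For these matrices, $|v(d_1/d_2)|\le v(Q)$ in \eqref{eq:translate}. The same is true for the matrix $\smat Q001$ that defines $\Theta$. With \eqref{eq:theta} and \eqref{eq:bounded} we obtain
\[
v(G|\gamma)\ge-\big(|\kappa|+\tfrac32\big)v(Q)-O(1).\qedhere
\]
\end{proof}

\subsection{The determinant $D$}

A \emph{frame of size $k$} consists of matrices $\sigma_1,\dots,\sigma_k$ and $\sigma_1',\dots,\sigma_k'$ in $\SL_2(\Z)$ with two properties. First,
\[
\sigma_i\equiv I\pmod{N_0Rs_2},\qquad\sigma_j'\equiv I\pmod{N_0Rs_1}.
\]
Second, the top rows of the $\sigma_i$ are pairwise non-proportional modulo $s_1$, and the top rows of the $\sigma'_j$ are pairwise non-proportional modulo $s_2$. The determinant of the frame is
\[
D=\det\big(G|\sigma_i\sigma_j'\big)_{1\le i,j\le k},
\]
with $D=1$ when $k=0$. It is a weakly holomorphic form of weight $kw$ on $\Gamma(MR)$, with coefficients in $\Q(e(1/MR))$, and $v(D)\ge0$. We call the frame \emph{nondegenerate} if $v(D)=0$.

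Now let $\gamma=\smat abcd$ be chosen uniformly at random in $\Gamma(MR)\backslash\Gamma_0(R)$. Its reductions modulo $N_0$, $s_1$, $s_2$ and $R$ are independent. The first three are uniform in the respective groups $\SL_2$, and the last is uniform among the upper triangular matrices of determinant $1$. We have $D|\gamma=\det(G|\sigma_i\sigma_j'\gamma)$, and
\begin{equation}\label{eq:crt}
\sigma_i\sigma_j'\gamma\equiv
\begin{cases}\gamma&\pmod{N_0R},\\ \sigma_i\gamma&\pmod{s_1},\\ \sigma_j'\gamma&\pmod{s_2}.\end{cases}
\end{equation}

We say that row $i$ is \emph{exceptional} for $\gamma$ if $s_1$ divides the upper left entry of $\sigma_i\gamma$. Exceptional columns are defined in the same way, using $\sigma_j'$ and $s_2$. By the second property of a frame, at most one row and at most one column are exceptional. An exceptional row exists with probability $k/(s_1+1)$, and an exceptional column with probability $k/(s_2+1)$. By \eqref{eq:crt}, the upper left entry of $\sigma_i\sigma'_j\gamma$ is divisible by $s$ if and only if row $i$ and column $j$ are both exceptional.

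Write $\ord^+=\max(\ord,0)$ and $\ord^-=\max(-\ord,0)$.

\begin{lemma}\label{lem:mean}
There is a constant $C_1$ such that every nondegenerate frame of size $k\le L$ satisfies
\[
\E\ord^+(D|\gamma)\le C_1\frac{kL^3}Q.
\]
\end{lemma}

\begin{proof}
We may assume that $k\ge1$. By Lemma \ref{lem:denom}, $v(D|\gamma)\ge-k\mu$ for all $\gamma\in\SL_2(\Z)$. So Theorem \ref{thm:sturm} gives
\[
\E\ord(D|\gamma)\le\frac{k|w|}{12}+(k\mu+1)R\ll kQ^2\log Q\le\frac{kL^3}Q.
\]

To bound the negative part we use Lemma \ref{lem:G}(i). If $a^2r\notin\mathcal E$, then every entry has nonnegative order, and $\ord^-(D|\gamma)=0$. By \eqref{eq:fibres}, the event $a^2r\in\mathcal E$ has probability $O(1/Q)$. It is independent of $\gamma$ modulo $s$.

In any case, every entry has order at least $-4\Lambda$, except possibly for one entry of order at least $-\Lambda s^2$. That entry can occur only when there are both an exceptional row and an exceptional column, which has probability at most $k^2/s$. Hence
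\[
\E\ord^-(D|\gamma)\ll\frac1Q\Big(k+\frac{k^2}s\cdot s^2\Big)\ll\frac{kL^3}Q.
\]
Since $\ord^+=\ord+\ord^-$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:rank}
There is a constant $\varepsilon\in(0,\frac12]$ such that, for all large $L$, a nondegenerate frame of size $\lfloor\varepsilon L\rfloor$ exists.
\end{lemma}

\begin{proof}
Choose $\varepsilon\in(0,\frac12]$ with $4N^3C_1\varepsilon\le|\nu_0|/2$. The empty frame is nondegenerate. We show that a nondegenerate frame of size $k<\varepsilon L$, with determinant $D$, extends to one of size $k+1$.

Consider the event that $\gamma\equiv\gamma_0\pmod N$, that $a\equiv a_0\pmod Q$, and that no row or column is exceptional. The first two conditions are compatible, and they hold with probability at least $1/(N^3Q)$. The third is independent of them and has probability at least $1/4$. By Lemma \ref{lem:mean} this event contains a matrix $\gamma$ with
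\begin{equation}\label{eq:smallminor}
\ord(D|\gamma)\le4N^3Q\cdot C_1\frac{kL^3}Q\le\frac{|\nu_0|}2L^4.
\end{equation}

Choose $\sigma_{k+1}\equiv I\pmod{N_0Rs_2}$ and $\sigma'_{k+1}\equiv I\pmod{N_0Rs_1}$ such that
\[
\sigma_{k+1}\gamma\equiv\smat0{-1}10\pmod{s_1},\qquad
\sigma'_{k+1}\gamma\equiv\smat0{-1}10\pmod{s_2}.
\]
The new row and column are exceptional for $\gamma$ and the old ones are not. So we obtain a frame of size $k+1$. Let $D'$ be its determinant, and put $\delta=\sigma_{k+1}\sigma'_{k+1}\gamma$. Then
\[
D'|\gamma=(G|\delta)(D|\gamma)+S,
\]
where $S$ is a signed sum of products of $k+1$ entries other than $G|\delta$. By Lemma \ref{lem:G}(i), $\ord S\ge-4\Lambda(k+1)$. By \eqref{eq:crt}, Lemma \ref{lem:G}(ii) applies to $\delta$. Together with \eqref{eq:smallminor} it gives
\[
\ord\big((G|\delta)(D|\gamma)\big)\le\nu_0s^2+Q+\frac{|\nu_0|}2L^4\le-\frac{|\nu_0|}2L^4+L.
\]
For large $L$ this is less than $-4\Lambda(k+1)$. So the two terms do not cancel on reduction, and $v(D'|\gamma)=0$. By Theorem \ref{thm:DR}, $v(D')=0$.
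\end{proof}

\subsection{The coefficients $\phi(sm)$}
\label{subsec:multiples}

\begin{lemma}\label{lem:multiples}
For all large $L$ there are $\gg LQ$ positive integers $m\ll L^5/Q$ with $\ell\nmid\phi(sm)$.
\end{lemma}

\begin{proof}
Take a nondegenerate frame of size $k=\lfloor\varepsilon L\rfloor$. Let $\Omega$ be the event that $\gamma\equiv I\pmod N$ and that no row or column is exceptional. It has probability at least $1/(4N^3)$. Conditionally on $\Omega$, the entry $a$ is uniform among the $Q/P$ classes modulo $Q$ with $a\equiv1\pmod P$.

Let $\gamma\in\Omega$. Then Lemma \ref{lem:G}(iii) applies to each matrix $\sigma_i\sigma_j'\gamma$, with some integer $x=x_{ij}$. By \eqref{eq:crt}, $x_{ij}$ modulo $s_1$ depends only on $i$, and $x_{ij}$ modulo $s_2$ depends only on $j$. Hence $e(x_{ij}/s)=\xi_i\xi_j'$ for certain roots of unity $\xi_i$ and $\xi_j'$, and
\[
G|\sigma_i\sigma_j'\gamma=\Theta\sum_{m\equiv sa^2r\pmod Q}\xi_i^m\cdot\phi(sm)q^{m/s}\cdot(\xi_j')^m.
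\]
The Cauchy--Binet formula gives
\begin{equation}\label{eq:CB}
D|\gamma=\Theta^k\sum_{m_1<\dots<m_k}\det(\xi_i^{m_h})\det\big((\xi_j')^{m_h}\big)\prod_{h=1}^k\phi(sm_h)q^{m_h/s},
\end{equation}
where the $m_h$ run over the nonnegative integers congruent to $sa^2r$ modulo $Q$.

Since $v(D|\gamma)=0$, this class contains at least $k$ integers $m$ with $\ell\nmid\phi(sm)$. Let $m_1(a)<\dots<m_k(a)$ be the first $k$ of them. Then \eqref{eq:CB} shows that
\[
\ord(D|\gamma)\ge\frac{m_1(a)+\dots+m_k(a)}s\ge\frac k{2s}\,m_{\lceil k/2\rceil}(a).
\]
By Lemma \ref{lem:mean}, the average of $m_{\lceil k/2\rceil}(a)$ over $a\equiv1\pmod P$ is therefore $\ll sL^3/Q\ll L^5/Q$.

So for at least half of these $a$, the class $sa^2r$ modulo $Q$ contains $\lceil k/2\rceil$ integers $m\ll L^5/Q$ with $\ell\nmid\phi(sm)$. By \eqref{eq:fibres}, this accounts for $\gg Q$ distinct classes. At most one of the integers found is $0$, and the lemma follows.
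\end{proof}

\subsection{The main theorem}

We can now prove the general result.

\begin{theorem}\label{thm:main}
Let $\ell$ be a prime. Let $f=\sum\phi(n)q^n$ be a weakly holomorphic modular form of half-integral weight or a mock theta function, with integer coefficients and a pole modulo $\ell$. Suppose that $f$ is supported on an arithmetic progression $\mathcal A$, which may be all of $\Z$. Then for every integer $\rho$, as $X\to\infty$,
\[
\#\{n\in\mathcal A:\ 1\le n\le X,\ \ \phi(n)\not\equiv\rho\pmod\ell\}\gg\frac{X^{2/3}}{(\log X)^3}.
\]
\end{theorem}

\begin{proof}
\emph{Step 1: $f$ is weakly holomorphic and $\rho=0$.} By the prime number theorem for the progression $1$ modulo $N$, there are $\gg L^2/(\log L)^2$ choices of the pair $\{s_1,s_2\}$. For each of them, Lemma \ref{lem:multiples} and \eqref{eq:Q} give $\gg LQ$ positive multiples $n$ of $s_1s_2$ with $\ell\nmid\phi(n)$ and
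\[
n\le C_2L^6(\log L)^{1/3},
\]
where $C_2$ is a constant. Choose $L$ so that the right side equals $X$. Then $X<L^7$, so each $n\le X$ has at most six prime factors exceeding $L$, and it arises from at most $15$ pairs. The number of distinct $n$ obtained is therefore
\[
\gg\frac{L^3Q}{(\log L)^2}\gg\frac{L^4}{(\log L)^{7/3}}\gg\frac{X^{2/3}}{(\log X)^{23/9}}\gg\frac{X^{2/3}}{(\log X)^3}.
\]

\emph{Step 2: $f$ is weakly holomorphic and $\rho$ is arbitrary.} Let $t>\Lambda/|\nu_0|$ be a prime that is congruent to $1$ modulo $N$ and modulo the common difference of $\mathcal A$. The form
\[
f_1=f-f|U_t=\sum_n\big(\phi(n)-\phi(tn)\big)q^n\in M_\kappa^!(Nt)
\]
is supported on $\mathcal A$. Take $\gamma\equiv\gamma_0\pmod N$ with $t\mid c$, and apply Lemma \ref{lem:translate} to
\[
f|U_t=\frac1t\sum_{j\bmod t}f\Big(\frac{\tau+j}t\Big).
\]
Every term has $\lambda=1/t$, so all exponents of $(f|U_t)|\gamma$ exceed $\nu_0$. Thus $f_1$ has a pole modulo $\ell$, and Step 1 applies to it. If $\ell\nmid\phi(n)-\phi(tn)$, then $n$ and $tn$ both lie in $\mathcal A$, and at least one of $\phi(n)$ and $\phi(tn)$ is incongruent to $\rho$. This gives the result for $f$.

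\emph{Step 3: $f$ is a mock theta function.} Let $t>\Lambda/|\nu_0|$ be a prime with $t\equiv1\pmod N$ that divides none of the finitely many $d$ occurring in the non-holomorphic part of $\widehat f$. No exponent $-dm^2$ is congruent to $t$ modulo $t^2$. Hence
\[
f_2=\sum_{n\equiv t\pmod{t^2}}\phi(n)q^n=\frac1{t^2}\sum_{j\bmod t^2}e(-j/t)\,\widehat f\Big(\tau+\frac j{t^2}\Big)
\]
lies in $M^!_\kappa(Nt^4)$. Take $\gamma\equiv\gamma_0\pmod N$ with $c=t^2c'$ and $t\nmid c'$. In Lemma \ref{lem:translate}, with $\alpha=\smat{t^2}j0{t^2}$, the $j$-th term has $\lambda=\gcd(a+jc',t^2)^2$. This equals $t^4$ for exactly one $j$, and is at most $t^2$ for the others. Since $\nu_0t^4<-\Lambda t^2$, the coefficient of $q^{\nu_0t^4}$ in $f_2|\gamma$ is a unit. We now apply Step 2 to $f_2$ and the progression $\{n\in\mathcal A:\ n\equiv t\pmod{t^2}\}$.
\end{proof}

\subsection{Some examples}

It remains to check that the generating functions of Section \ref{sec:intro} have poles modulo $\ell$.

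\begin{example}
(Proof of Theorem \ref{thm:p}). If $\ell\nmid A$, we pass to the subprogression on which $\ell\mid n$. So we may assume that $\ell\mid A$. Then $1-24B$ is the square of an $\ell$-adic unit. For $\ell=2$ and $\ell=3$ this is automatic, and for $\ell\ge5$ it follows from the hypothesis.

Let $A_0$ be the part of $A$ prime to $\ell$, let $Q$ be the largest power of $\ell$ dividing $24A$, and put $r=24B-1$. With $\eta(\tau)=q^{1/24}(q)_\infty$, let
\[
f_0=\sum_{n\equiv B\pmod{A_0}}p(n)q^{24n-1}
=\frac1{A_0}\sum_{j=0}^{A_0-1}\frac{e(-jr/24A_0)}{\eta(24\tau+j/A_0)}.
\]
This lies in $M^!_{-1/2}(N)$ for some $N=N_0P$. We must show that
\[
f=\pi_rf_0=\sum_{n\equiv B\pmod A}p(n)q^{24n-1}\in M^!_{-1/2}(NQ^2)
\]
has a pole modulo $\ell$.

Put $c'=PQ^2$ and $c=24A_0c'$. Choose $a$ prime to $c$ with $a^2r\equiv-A_0^2\pmod Q$, and complete $a$ and $c$ to a matrix $\gamma\in\SL_2(\Z)$. For $\alpha=\smat{24A_0}j0{A_0}$, the first column of $\alpha\gamma$ has greatest common divisor $24A_0g_j$, where $g_j=\gcd(a+jc',A_0)$. Under $\SL_2(\Z)$, the function $\eta$ changes only by roots of unity. So by \eqref{eq:translate}, the contribution of the $j$-th term to $f_0|\gamma$ begins with a root of unity times
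\[
A_0^{-1}g_j^{-1/2}q^{-g_j^2}.
\]
Exactly one $j$ has $g_j=A_0$. Hence the coefficient of $q^{-A_0^2}$ in $f_0|\gamma$ is a unit. By Corollary \ref{cor:half}(ii) we have $f|\gamma=\pi_{a^2r}(f_0|\gamma)$, which retains this term. Theorem \ref{thm:main}, with $\mathcal A=r+24A\Z$, now gives Theorem \ref{thm:p}.
\end{example}

\begin{example}
(Proof of Theorem \ref{thm:rank}). For every root of unity $z\ne1$, the series $q^{-1}R(z,q^{24})$ is a mock theta function of weight $1/2$ \cite{Zw1}, \cite{BO}, \cite[Thm.~7.1]{Za}, and $q^{-1}C(z,q^{24})$ is a weakly holomorphic form of weight $1/2$ (see \cite{Ma}). With $\zeta=e(1/t)$ we have
\[
\sum_{n\ge0}\big(N(0,t;n)-N(r,t;n)\big)q^{24n-1}
=\frac1t\sum_{j=1}^{t-1}(1-\zeta^{-rj})\,q^{-1}R(\zeta^j,q^{24}),
\]
and likewise with $M$ and $C$. The empty partition has rank and crank $0$, so both series begin with $q^{-1}$. They therefore have a pole modulo every prime, and Theorem \ref{thm:main} applies.
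\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Concluding remarks}

The hypothesis of a pole cannot simply be dropped from Theorem \ref{thm:main}, since $\theta$ has only about $\sqrt X$ nonzero coefficients up to $X$. For $f=\theta$ the series $H$ in \eqref{eq:H} is $\theta$ itself, and our matrices have rank at most one. Thus it is Lemma \ref{lem:rank} that separates the partition function from theta series.

Our results fall short of the expected positive proportion. They also do not show that any particular residue class, such as $0$ modulo $3$, contains infinitely many partition numbers. For $\ell=2$ and the whole sequence $p(n)$, the bound of \cite{Wa} is stronger than ours. The exponent $2/3$ comes from balancing the term $kQ^2\log Q$ in the proof of Lemma \ref{lem:mean} against the contribution $k^2s/Q$ of the poles. Improving it by this method would require a better treatment of one of the two.

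The rank and the crank are the cases of level $3$ and level $1$ in the family of Appell functions studied in \cite{CDG} and \cite{Zw2}. In higher levels, the generating functions of Garvan's $k$-ranks at roots of unity are mixed mock modular forms. The sieve in Step 3 does not then remove the non-holomorphic part, and we do not know whether Theorem \ref{thm:rank} holds for them.

\begin{thebibliography}{99}

\bibitem{Ah} S.~Ahlgren, \emph{Non-vanishing of the partition function modulo odd primes}, Mathematika \textbf{46} (1999), 185--192.

\bibitem{AK} S.~Ahlgren and B.~Kim, \emph{Mock theta functions and weakly holomorphic modular forms modulo $2$ and $3$}, Math. Proc. Cambridge Philos. Soc. \textbf{158} (2015), 111--129.

\bibitem{AO} S.~Ahlgren and K.~Ono, \emph{Congruence properties for the partition function}, Proc. Natl. Acad. Sci. USA \textbf{98} (2001), 12882--12884.

\bibitem{An} N.~Andersen, \emph{Classification of congruences for mock theta functions and weakly holomorphic modular forms}, Q. J. Math. \textbf{65} (2014), 781--805.

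\bibitem{AnG} G.~E.~Andrews and F.~G.~Garvan, \emph{Dyson's crank of a partition}, Bull. Amer. Math. Soc. (N.S.) \textbf{18} (1988), 167--171.

\bibitem{AtG} A.~O.~L.~Atkin and F.~G.~Garvan, \emph{Relations between the ranks and cranks of partitions}, Ramanujan J. \textbf{7} (2003), 343--366.

\bibitem{AS} A.~O.~L.~Atkin and H.~P.~F.~Swinnerton-Dyer, \emph{Some properties of partitions}, Proc. London Math. Soc. (3) \textbf{4} (1954), 84--106.

\bibitem{BGS} J.~Bella\"iche, B.~Green and K.~Soundararajan, \emph{Nonzero coefficients of half-integral weight modular forms mod $\ell$}, Res. Math. Sci. \textbf{5} (2018), Paper No.~6.

\bibitem{BO} K.~Bringmann and K.~Ono, \emph{Dyson's ranks and Maass forms}, Ann. of Math. (2) \textbf{171} (2010), 419--449.

\bibitem{CDG} S.~H.~Chan, A.~Dixit and F.~G.~Garvan, \emph{Rank-Crank-type PDEs and generalized Lambert series identities}, Ramanujan J. \textbf{31} (2013), 163--189.

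\bibitem{DR} P.~Deligne and M.~Rapoport, \emph{Les sch\'emas de modules de courbes elliptiques}, Lecture Notes in Math. \textbf{349}, Springer, 1973, 143--316.

\bibitem{Dy} F.~J.~Dyson, \emph{Some guesses in the theory of partitions}, Eureka \textbf{8} (1944), 10--15.

\bibitem{KO} W.~Kohnen and K.~Ono, \emph{Indivisibility of class numbers of imaginary quadratic fields and orders of Tate--Shafarevich groups of elliptic curves with complex multiplication}, Invent. Math. \textbf{135} (1999), 387--398.

\bibitem{Ma} K.~Mahlburg, \emph{Partition congruences and the Andrews--Garvan--Dyson crank}, Proc. Natl. Acad. Sci. USA \textbf{102} (2005), 15373--15376.

\bibitem{Mi} L.~Mirsky, \emph{The distribution of values of the partition function in residue classes}, J. Math. Anal. Appl. \textbf{93} (1983), 593--598.

\bibitem{NRS} J.-L.~Nicolas, I.~Z.~Ruzsa and A.~S\'ark\"ozy, \emph{On the parity of additive representation functions}, with an appendix by J.-P.~Serre, J. Number Theory \textbf{73} (1998), 292--317.

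\bibitem{On} K.~Ono, \emph{Distribution of the partition function modulo $m$}, Ann. of Math. (2) \textbf{151} (2000), 293--307.

\bibitem{Ra1} C.-S.~Radu, \emph{A proof of Subbarao's conjecture}, J. Reine Angew. Math. \textbf{672} (2012), 161--175.

\bibitem{Ra2} C.-S.~Radu, \emph{Proof of a conjecture by Ahlgren and Ono on the non-existence of certain partition congruences}, Trans. Amer. Math. Soc. \textbf{365} (2013), 4881--4894.

\bibitem{Se} J.-P.~Serre, \emph{Formes modulaires et fonctions z\^eta $p$-adiques}, Lecture Notes in Math. \textbf{350}, Springer, 1973, 191--268.

\bibitem{Sh1} G.~Shimura, \emph{Introduction to the Arithmetic Theory of Automorphic Functions}, Princeton University Press, 1971.

\bibitem{Sh2} G.~Shimura, \emph{On modular forms of half integral weight}, Ann. of Math. (2) \textbf{97} (1973), 440--481.

\bibitem{St} J.~Sturm, \emph{On the congruence of modular forms}, Lecture Notes in Math. \textbf{1240}, Springer, 1987, 275--280.

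\bibitem{Wa} L.~Wang, \emph{New lower bounds for even and odd values of the partition function}, arXiv:2611.10899 (2026).

\bibitem{Za} D.~Zagier, \emph{Ramanujan's mock theta functions and their applications (after Zwegers and Ono--Bringmann)}, Ast\'erisque \textbf{326} (2009), 143--164.

\bibitem{Zw1} S.~Zwegers, \emph{Mock Theta Functions}, Ph.D. thesis, Universiteit Utrecht, 2002.

\bibitem{Zw2} S.~Zwegers, \emph{Rank-Crank type PDE's for higher level Appell functions}, Acta Arith. \textbf{144} (2010), 263--273.

\end{thebibliography}

\end{document}
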